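\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\wid}{\mathrm{wd}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\boxit}[1]{\medskip\noindent\fbox{\parbox{0.97\textwidth}{#1}}\medskip}

\title{List-Decodable Graph Matching\\ up to the Optimal Breakdown Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

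\begin{abstract}
We study the problem of {\em matching two correlated dense random graphs when an adversary tampers with both}. The second graph is relabeled by a hidden permutation. The adversary leaves only an $\alpha$-fraction of the vertices honest, rewires the others at will, and makes $\delta n^2/2$ further edits among the honest vertices. The goal is to output a short list of candidate partners for each vertex. For all values of the parameters, we determine how many true partners such lists can contain, and we attain this number in polynomial time. Our main results are the following:

\medskip
\noindent{\bf Optimal List Recovery.}
Let $c$ be the transportation distance from the joint law of two corresponding edges to the set of product laws, and let $\beta=\sqrt{\max(0,\alpha^2-\delta/c)}$. We give a deterministic polynomial time algorithm whose lists have constant size and contain the true partners of $(\beta-\eps)n$ vertices. No algorithm with lists of size $o(n)$, efficient or not, achieves $(\beta+\eps)n$. In particular, any constant fraction of honest vertices suffices, at any constant correlation. The best previous efficient guarantee~\cite{Li25} needed the corruptions to lie in a principal minor of size $o(n/\log^{20}n)$.

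\medskip
\noindent{\bf The Breakdown Point.}
For two copies of $G(n,1/2)$ with correlation $\rho$, a constant fraction of the permutation can be recovered if and only if $\delta<(\sqrt{1+\rho}-1)\alpha^2$. Whenever this is possible, it is possible in polynomial time.

\medskip
Our main technical contribution is an algorithmic regularity lemma for graph matching. For {\em arbitrary} graphs, it computes short candidate lists and a low-complexity partition of the vertex pairs, such that under every matching that avoids the lists the two graphs are nearly independent within the cells.
\end{abstract}

\section{Introduction}

\subsection{Background}
This paper is about recovering the hidden vertex correspondence between two correlated random graphs after a large part of each has been altered. In the standard model~\cite{PG11}, corresponding vertex pairs of the two graphs receive their edge indicators from a joint law $\nu$ on $\{0,1\}^2$, independently over pairs. The second graph is then relabeled by a random permutation $\pi^*$. We take $\nu$ to be fixed, so the graphs are dense, and consider the following problem:

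\boxit{{\bf Problem 1: List-Decodable Graph Matching.}
We are given graphs $G_1,G_2$ on $[n]$ that an adversary produced from a correlated random pair. The adversary chose a set $H$ of at least $\alpha n$ {\em honest} vertices, changed arbitrarily all pairs not contained in $H$, in both graphs, and made at most $\delta n^2/2$ edits in total to the pairs inside $H$. We want to output $O(1)$ candidates for each vertex, so that $\pi^*(u)$ is a candidate of $u$ for as many $u\in H$ as possible.}

Some comments on this formulation are in order. The adversary knows the graphs and $\pi^*$, and its running time is unrestricted. Setting $\delta=0$ gives pure vertex corruption, and setting $\alpha=1$ gives pure edge corruption. Lists cannot be avoided. If $\alpha=1/k$, the adversary can turn each honest vertex of $G_2$ into $k$ vertices with identical neighborhoods, and the input then does not reveal the original. We say that $u$ is {\em recovered} if its list contains $\pi^*(u)$.

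\subsection{Matching Corrupted Random Graphs}
Without corruptions, the dense problem is well understood. After a quasi-polynomial time algorithm~\cite{BCL19} and polynomial time algorithms for large enough constant correlation~\cite{MRT23,MWXY23}, Ding and Li~\cite{DL22,DL23} obtained polynomial time at every constant correlation. These algorithms count subgraphs or iterate carefully tuned statistics, and their analyses do not allow for an adversary.

Much less is known with corruptions. Ameen and Hajek~\cite{AH23} introduced the vertex corruption model. Against a strong adversary, they proved that the maximum overlap estimator recovers a positive fraction of $\pi^*$, provided that only {\em one} graph is attacked and, in the dense case, that the corrupted fraction is below a bound that never exceeds $7\%$. No efficient algorithm is known for this estimator. Li~\cite{Li25} gave the first efficient algorithm that tolerates perturbations of size $n^{1-o(1)}$. It matches correlated Wigner matrices when the corruptions in each lie in a principal minor of size $o(n/\log^{20}n)$. The optimal scale of corruption is left open there. Thus, even the statistical limit for an adversary that attacks both graphs has been unknown.

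\begin{question}\label{qn}
How much corruption can graph matching tolerate, and how much of the permutation can be recovered at each level of corruption? Can a polynomial time algorithm do as well?
\end{question}

We answer Question~\ref{qn} for dense graphs, with recovery measured as in Problem~1.

\subsection{Our Contributions}
The answer depends on $\nu$ through one number, the cost per pair of making the two graphs independent:
\begin{equation}\label{eq:c}
c(\nu)=\min\big\{\E\big[|a-a'|+|b-b'|\big]\;:\;(a,b)\sim\nu,\ \ a',b'\in\{0,1\}\text{ independent of each other}\big\}.
\end{equation}
The minimum is over joint laws of $(a,b,a',b')$. It is positive unless $\nu$ is a product law. In this section we fix a non-product $\nu$, $0<\alpha\le1$ and $\delta\ge0$, and we write
$$\beta=\sqrt{\max\{0,\ \alpha^2-\delta/c(\nu)\}}\;.$$

\paragraph{Optimal List Recovery.} Our main result is the following algorithm:

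\begin{theorem}[List-Decodable Graph Matching]\label{thm:main}
For every $\eps>0$ there is a deterministic polynomial time algorithm that outputs lists of size $O_{\nu,\eps}(1)$ and has the following guarantee. With probability $1-e^{-\Omega(n^2)}$ over the clean graphs, whatever the adversary does, at least $(\beta-\eps)n$ honest vertices are recovered.
\end{theorem}

The fraction $\beta$ cannot be improved, even with unlimited computation and much longer lists:

\begin{theorem}[Minimax Bound]\label{thm:lb}
For every $\eps>0$ and all large $n$, there is a randomized adversary against which any algorithm with lists of size at most $K$ recovers at most $(\beta+\eps)n+2K+1$ vertices in expectation.
\end{theorem}

\paragraph{The Breakdown Point.}
For $0<\rho\le1$, let $\nu_\rho$ be the law of two unbiased bits with correlation $\rho$. It describes two correlated copies of $G(n,1/2)$.

\begin{corollary}[Breakdown Point]\label{cor:break}
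We have $c(\nu_\rho)=\sqrt{1+\rho}-1$. If $\delta<c(\nu)\alpha^2$, then in polynomial time we can output $O(1)$ permutations, one of which agrees with $\pi^*$ on $\Omega(n)$ vertices with high probability. If $\delta\ge c(\nu)\alpha^2$, no algorithm can do so.
\end{corollary}

For example, two isomorphic copies of $G(n,1/2)$ remain partially matchable until the total number of edits reaches a $\sqrt2-1\approx41.4\%$ fraction of $\binom n2$. When no vertex is hit too hard, the lists lead to the entire permutation:

\begin{corollary}[Exact Recovery]\label{cor:exact}
Let $\nu=\nu_\rho$ and $\alpha=1$. Suppose that each vertex is incident to at most $\rho^2n/100$ edits in the two graphs together. Then a randomized polynomial time algorithm outputs $\pi^*$ with high probability.
\end{corollary}

\paragraph{\em Discussion and Comparison to Prior Work.}
For $\delta=0$, Theorem~\ref{thm:main} recovers almost all honest vertices for every constant $\alpha>0$. In contrast to~\cite{AH23}, the algorithm is efficient, both graphs may be attacked, and the corrupted vertices may form a large majority. The signs of Wigner matrices with correlation $\rho_0$ follow $\nu_\rho$ with $\rho=(2/\pi)\arcsin\rho_0$. Hence Corollary~\ref{cor:exact} improves the size of the corrupted minors in~\cite{Li25} from $o(n/\log^{20}n)$ to $\Omega(n)$.

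Our results have three limitations. They apply to dense graphs only. The list size and the exponent of the running time are exponential in $\poly(1/\eps)$, for fixed $\nu$. Finally, $\beta$ is the optimal fraction for lists, and we do not determine the optimal overlap of a single permutation.

\subsection{Related Work}
\noindent{\bf List-Decodable Learning.}
Returning a short list when good data is in the minority goes back to~\cite{BBV08,CSV17}. Spreading a pseudo-distribution over all plausible solutions is a standard way to obtain such a list~\cite{KKK19,RY20}, and our peeling routine is a variant of it. The device of substituting sampled points into a multilinear test to lower its degree is used for list-decodable mean estimation in~\cite{DKS18}.

\medskip
\noindent{\bf Quadratic Assignment.}
Graph edit distance can be approximated within $\eps n^2$ in quasi-polynomial time~\cite{AFK02}, and in polynomial time for graphs of bounded VC dimension~\cite{DGNN26}. Random graphs have unbounded VC dimension. See~\cite{MVVW26} for convex relaxations of random alignment, and~\cite{OWWZ14} for sum-of-squares lower bounds on specially constructed instances.

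\medskip
\noindent{\bf Tools.}
Guessing a constant number of vertices to strengthen a signal appears in~\cite{AKS98} for planted clique and in~\cite{DL22} for matching. We implement it by conditioning a pseudo-distribution, as in~\cite{BRS11}. Our refinement loop is the energy increment argument behind weak regularity~\cite{FK99,TTV09} and multicalibration~\cite{HKRR18}. Rounding to random matrices with bounded fourth moments is familiar from the noncommutative Grothendieck inequality~\cite{NRV14}.

\subsection{Overview of Techniques}

\paragraph{Challenges of the Large Corruption Regime.}
With few corruptions, every permutation of nearly maximum overlap is close to $\pi^*$. With many corruptions this fails. The adversary can insert the same highly symmetric graph into both inputs and so create a huge number of permutations that score better than $\pi^*$. We must identify such planted structure and discount it, without discounting any of the honest correlation.

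\paragraph{Many Solutions Imply Low Complexity.}
Our starting observation is that an abundance of good matchings is itself useful. Suppose that a distribution over good matchings is {\em spread}, meaning that it uses each vertex pair $(u,v)$ with probability at most $\eta$. Relabel $G_2$ by a matching from this distribution and take the average. The resulting matrix correlates with $G_1$. On the other hand, the family of all such averages, over all graphs and all spread distributions, has Rademacher width $O(\sqrt\eta)$. So {\em no} member of the family correlates with the clean graphs, however the adversary arranged for it to arise.

This gives a dichotomy. Either short lists capture all good matchings, or we find a low-complexity matrix that correlates with $G_1$. In the second case we use this matrix to refine a partition of the vertex pairs, subtract the cell averages from $G_1$, and repeat. After a constant number of rounds, any part of $\pi^*$ that the lists miss must make $G_1$ and $G_2$ look independent in the cells. The clean graphs still look like $\nu$ in the cells. Hence the adversary has paid $c(\nu)$ for each honest pair that touches a missed vertex, and this yields $\beta$.

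\paragraph{Making the Dichotomy Efficient.}
We can only optimize over pseudo-distributions, so we need the width bound for them too. By decoupling, it suffices to show that a pseudo-distribution of constant degree cannot align two {\em independent} random sign matrices. The natural spectral bound is of the same order as the trivial bound $n^2$. To beat it, we condition on the images of $O(t)$ sampled vertices. This confines the alignment to an $O(t^{-1/2})$-fraction of the vertex pairs. Gaussian rounding then produces sparse real matrices with small Schatten $4$-norm, and a net argument rules these out.

\subsection{Organization}
Section~\ref{sec:prelims} contains definitions and standard facts. Section~\ref{sec:alg} presents and analyzes the algorithm. Section~\ref{sec:lb} proves the minimax bound and computes the breakdown point. Corollary~\ref{cor:exact} is proved in Appendix~\ref{app}.

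\section{Definitions and Preliminaries}\label{sec:prelims}

\subsection{Notation and Basic Definitions}
Matrices are $n\times n$, and $n$ is assumed large in terms of all other parameters. We identify a graph with its $0/1$ adjacency matrix. We write $J$ for the all-ones matrix, $M\circ N$ for the entrywise product, and $\ip MN=\sum_{u,w}M_{uw}N_{uw}$. The operator, Frobenius and Schatten $4$-norms are $\|M\|$, $\|M\|_F$ and $\|M\|_4=(\mathrm{tr}(MM^T)^2)^{1/4}$. A {\em random sign matrix} has independent uniform $\pm1$ entries. By~\cite[Theorem 4.4.5]{Ver18}, its operator norm is at most $C_0\sqrt n$ with probability $1-e^{-\Omega(n)}$, for an absolute constant $C_0$.

A set $\Gamma\subseteq[n]^2$ is {\em $K$-bounded} if it has at most $K$ elements in each row and each column. The list of $u$ is $\{v:(u,v)\in\Gamma\}$. A {\em partial matching} is a $1$-bounded set, viewed as a partial injection. For partial matchings $\pi,\tau$, we let $N^{\pi,\tau}$ be the matrix whose $(u,w)$ entry is $N_{\pi(u)\tau(w)}$ when this is defined, and $0$ otherwise.

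A {\em fractional partition} is a finite list $\mathcal P$ of nonzero matrices $W\in[0,1]^{n\times n}$, called {\em cells}, that sum to $J$. We write $|W|=\ip WJ$, and $p_W=\ip W{G_1}/|W|$ for the density of $G_1$ in $W$.

\subsection{Formal Problem Definition}
\begin{definition}[Corrupted Pair]\label{def:model}
Let $A,B$ be graphs on $[n]$ with $(A_{uw},B_{uw})\sim\nu$ independently for $u<w$. Let $\pi^*$ be an independent uniform permutation. For graphs $G_1,G_2$ on $[n]$, set
$$\cost(u,w)=|G_1(u,w)-A_{uw}|+|G_2(\pi^*u,\pi^*w)-B_{uw}|\;.$$
We call $(G_1,G_2)$ an {\em $(\alpha,\delta)$-corrupted pair} with honest set $H$ if $|H|\ge\alpha n$ and $\sum_{(u,w)\in H^2}\cost(u,w)\le\delta n^2$.
\end{definition}
The sum is over ordered pairs, so it counts each edit twice.

For laws on $\{0,1\}^2$, let $d$ be the transportation distance for the Hamming metric. Then $d$ is a metric, $d(\lambda,\lambda')\le\|\lambda-\lambda'\|_1$, and $c(\nu)$ is the $d$-distance from $\nu$ to the set of product laws.

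\subsection{Basics of Rademacher Width}
The {\em width} of a bounded family $\mathcal C$ of matrices is $\wid(\mathcal C)=n^{-2}\,\E\sup_{M\in\mathcal C}\ip SM$, where $S$ is a random sign matrix.

\begin{fact}[Contraction, {\cite[Lemma 26.9]{SB14}}]\label{fact:contr}
Applying to each entry a fixed $\ell$-Lipschitz function, which may depend on the position, multiplies the width by at most $\ell$.
\end{fact}

For $\mathcal F,\mathcal F'\subseteq[0,1]^{n\times n}$, let $\mathcal F\circ\mathcal F'$ be the family of entrywise products. Write $ab=(a+b)^2/4-(a-b)^2/4$, and note that $s^2/4$ is $1$-Lipschitz on $[0,2]$ and $1/2$-Lipschitz on $[-1,1]$. Fact~\ref{fact:contr} gives
\begin{equation}\label{eq:prod}
\wid(\mathcal F\circ\mathcal F')\le\tfrac32\big(\wid(\mathcal F)+\wid(\mathcal F')\big)\;.
\end{equation}

\subsection{Basics of Pseudo-Matchings}
Let $X=(x_{uv})$ and $Y=(y_{wz})$ be matrices of variables. The {\em matching constraints} are
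$$x_{uv}^2=x_{uv},\qquad x_{uv}x_{uv'}=0\ \ (v\ne v'),\qquad x_{uv}x_{u'v}=0\ \ (u\ne u'),$$
together with the same equations for $Y$. Their solutions are the pairs $(\pi,\tau)$ of partial matchings, and at such a point $XNY^T=N^{\pi,\tau}$.

\begin{definition}[Pseudo-Matching]
For even $D\ge4$, a {\em degree-$D$ pseudo-matching} is a linear functional $\pE$ on polynomials of degree at most $D$ such that $\pE[1]=1$, $\pE[q^2]\ge0$ whenever $\deg q\le D/2$, and $\pE$ vanishes on all multiples of the constraints of degree at most $D$. It is {\em $\eta$-spread} if $\pE[x_{uv}]\le\eta$ for all $u,v$.
\end{definition}

Call each of $x_{uv}$, $1-\sum_vx_{uv}$, $1-\sum_ux_{uv}$, and their analogues for $Y$, an {\em indicator}. A product $h$ of $j\le D/2$ indicators satisfies $h^2=h$ modulo the constraints, so $\pE[h]\ge0$. In particular, $\pE[x_{uv}]$ and $\pE[x_{uv}y_{wz}]$ are nonnegative, and
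\begin{equation}\label{eq:marg}
\sum_v\pE[g\,x_{uv}]\le\pE[g],\qquad\sum_u\pE[g\,x_{uv}]\le\pE[g]
\end{equation}
when $g$ is $1$ or a variable. The same holds for $Y$. If $\pE[h]>0$, then $\pE_h[q]=\pE[hq]/\pE[h]$ is a pseudo-matching of degree $D-2j$, because $\pE[hq^2]=\pE[(hq)^2]$. If $\pE[h]=0$, then $\pE[hq]=0$ for $\deg q\le D/2$, by Cauchy--Schwarz.

\begin{fact}\label{fact:sdp}
Let $\Gamma\subseteq[n]^2$. Among degree-$D$ pseudo-matchings in which the variables $x_{uv}$, $(u,v)\in\Gamma$, are set to zero, a rational linear objective can be maximized up to additive error $1$ in time polynomial in $n^D$ and the input length.
\end{fact}
\begin{proof}
This is a semidefinite program whose unknowns, the moments, lie in $[-1,1]$. Its moment matrix is indexed by the admissible pairs $(\pi,\tau)$ of total size at most $D/2$. The uniform distribution on these $m=n^{O(D)}$ pairs has moment matrix $ZZ^T/m$, where $Z$ is the inclusion matrix. By M\"obius inversion, $Z^{-1}$ has entries in $\{0,\pm1\}$, so the least eigenvalue is at least $m^{-3}$. The feasible region therefore contains a known ball of radius $n^{-O(D)}$. The ellipsoid method~\cite{GLS88} returns an exactly feasible point of the required value.
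\end{proof}

\section{List-Decodable Matching Algorithm}\label{sec:alg}

This section proves the following more precise form of our main result:

\begin{theorem}\label{thm:formal}
For every $0<\eps<1$ there is a deterministic algorithm that, given only $G_1$ and $G_2$, runs in time $n^{O_\eps(1)}$ and outputs an $O_\eps(1)$-bounded set $\Gamma$ with the following property. For every $\nu$, with probability $1-e^{-\Omega_\eps(n^2)}$ over $(A,B)$, for every $\pi^*$ and every $(\alpha,\delta)$-corrupted pair with honest set $H$, the set $Z=\{u\in H:(u,\pi^*u)\in\Gamma\}$ satisfies
$$c(\nu)\big(|H|^2-|Z|^2\big)\le(\delta+\eps)n^2\;.$$
\end{theorem}

Using $c(\nu)\eps^2$ in place of $\eps$ gives $|Z|^2\ge(\alpha^2-\delta/c(\nu)-\eps^2)n^2$, and Theorem~\ref{thm:main} follows.

\paragraph{Structure of this Section.}
Section~\ref{ssec:rep} isolates the only property of the clean graphs that we use. Section~\ref{ssec:main} states our regularity lemma and derives Theorem~\ref{thm:formal} from it. Section~\ref{ssec:peel} gives the basic subroutine, which returns candidate lists together with a test matrix. Sections~\ref{ssec:cert} and~\ref{ssec:width} show that these test matrices have small width. Section~\ref{ssec:together} assembles the pieces.

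\subsection{Representative Pairs}\label{ssec:rep}
\begin{definition}[Representative Pair]
The pair $(A,B)$ is {\em $\zeta$-representative} for $\mathcal C\subseteq[0,1]^{n\times n}$ if, for all $W\in\mathcal C$, $U,V\subseteq[n]$ and $(a,b)\in\{0,1\}^2$,
$$\Big|\sum_{(u,w)\in U\times V}W_{uw}\big(\ind[(A_{uw},B_{uw})=(a,b)]-\nu(a,b)\big)\Big|\le\zeta n^2\;.$$
\end{definition}

\begin{lemma}\label{lem:rep}
Let $\zeta>0$ be a constant and let $\mathcal C$ be a fixed family with $\wid(\mathcal C)\le\zeta$. Then $(A,B)$ is $4\zeta$-representative for $\mathcal C$ with probability $1-e^{-\Omega(\zeta^2n^2)}$.
\end{lemma}
\begin{proof}
Fix $U,V,a,b$. Let $I_{uw}$ denote the indicator in the definition, and let $F$ be the supremum over $W$ of the sum, without the absolute value. The terms with $u<w$ are independent. If $I'$ is an independent copy of $I$, symmetrization bounds their expected supremum by $\E\sup_W\sum S_{uw}(I_{uw}-I'_{uw})W_{uw}$. This is at most $\zeta n^2$ by Fact~\ref{fact:contr}. The terms with $u>w$ are handled in the same way, and the diagonal contributes at most $n$. So $\E F\le2\zeta n^2+n$.

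Resampling one pair changes $F$ by at most $2$. By McDiarmid's inequality, $F\le4\zeta n^2$ except with probability $e^{-\zeta^2n^2}$. The same holds for the negated sum. A union bound over the $8\cdot4^n$ cases finishes the proof.
\end{proof}

\subsection{Main Decomposition and Proof of Theorem~\ref{thm:formal}}\label{ssec:main}
For $b\in\{0,1\}$, let $N_b$ be the matrix with entries $\ind[G_2(v,z)=b]$. The following proposition is the core of the algorithm. It makes no assumption on the two graphs.

\begin{proposition}[Regularity Lemma for Matching]\label{prop:reg}
For every $0<\gamma<1$ there are constants $K,L$, a family $\mathcal C\subseteq[0,1]^{n\times n}$ that depends only on $n$ and $\gamma$, and an algorithm {\tt Decompose} with the following guarantees. Given any graphs $G_1,G_2$ on $[n]$, it runs in time $n^{O_\gamma(1)}$ and outputs a $K$-bounded set $\Gamma$ and a fractional partition $\mathcal P$ such that:
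\begin{enumerate}
\item[(i)] $\mathcal P$ has at most $L$ cells, they all belong to $\mathcal C$, and $\wid(\mathcal C)\le\gamma/L$.
\item[(ii)] For all partial matchings $\pi,\tau$ with $\pi\cap\Gamma=\emptyset$,
$$\sum_{W\in\mathcal P}\ \sum_{b\in\{0,1\}}\big|\ip{(G_1-p_WJ)\circ W}{N_b^{\pi,\tau}}\big|\le\gamma n^2\;.$$
\end{enumerate}
\end{proposition}

Its proof takes up Sections~\ref{ssec:peel}--\ref{ssec:together}. We first show that it implies the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:formal} given Proposition~\ref{prop:reg}]
Run {\tt Decompose} with $\gamma=\eps/54$ and output $\Gamma$. By Lemma~\ref{lem:rep}, we may assume that $(A,B)$ is $(4\gamma/L)$-representative for $\mathcal C$. Let $U=H\setminus Z$ be the set of missed honest vertices. We claim that, for every $V\subseteq H$,
\begin{equation}\label{eq:rect}
\sum_{(u,w)\in U\times V}\cost(u,w)\ge c(\nu)|U||V|-18\gamma n^2\;.
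\end{equation}

For each cell $W$, let $m_W=\sum_{U\times V}W_{uw}$, so that $\sum_Wm_W=|U||V|$. If $m_W>0$, draw $(u,w)\in U\times V$ with probability $W_{uw}/m_W$. Let $\nu_W$ be the law of $(A_{uw},B_{uw})$, and let $\lambda_W$ be the law of $(G_1(u,w),G_2(\pi^*u,\pi^*w))$. Let $\lambda'_W$ be the product of $\mathrm{Bernoulli}(p_W)$ with the second marginal of $\lambda_W$. Since $\lambda'_W$ is a product law,
$$c(\nu)\le\|\nu-\nu_W\|_1+d(\nu_W,\lambda_W)+\|\lambda_W-\lambda'_W\|_1\;.$$
We multiply by $m_W$, sum over the cells, and bound the three resulting terms.
\begin{itemize}
\item By representativeness, the first is at most $L\cdot4\cdot(4\gamma/L)n^2=16\gamma n^2$.
\item The draw of $(u,w)$ couples $\nu_W$ with $\lambda_W$, so the second is at most $\sum_{U\times V}\cost(u,w)$.
\item Let $\pi$ and $\tau$ be the restrictions of $\pi^*$ to $U$ and $V$. Then $\pi\cap\Gamma=\emptyset$ and
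$$m_W\|\lambda_W-\lambda'_W\|_1=2\sum_b\big|\ip{(G_1-p_WJ)\circ W}{N_b^{\pi,\tau}}\big|\;.$$
By (ii), the third is at most $2\gamma n^2$.
\end{itemize}
This proves \eqref{eq:rect}. Apply it with $V=U$ and with $V=Z$. Since the cost is symmetric, the second bound also holds for $Z\times U$. Adding the three bounds gives
$$\delta n^2\ge c(\nu)\big(|U|^2+2|U||Z|\big)-54\gamma n^2=c(\nu)\big(|H|^2-|Z|^2\big)-\eps n^2\;.\qedhere$$
\end{proof}

\subsection{Basic Peeling Routine}\label{ssec:peel}
For $0<\eta<1$ and even $D\ge4$, our family of test matrices is
$$\mathcal R_{\eta,D}=\big\{\pE[XNY^T]\;:\;N\in[0,1]^{n\times n},\ \pE\text{ an $\eta$-spread pseudo-matching of degree }D\big\}\;.$$
It contains $0$, and by \eqref{eq:marg} it lies in $[0,1]^{n\times n}$. The next routine repeatedly forbids the pairs that a good solution uses heavily.

\boxit{{\bf Algorithm} {\tt Peel}\\
Input: $M\in[-1,1]^{n\times n}$, $N\in\{0,1\}^{n\times n}$, and parameters $\eta,D$.
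\begin{enumerate}
\item Let $k=\lceil2/\eta\rceil$ and $\Gamma=\emptyset$.
\item For $j=1,\dots,k$:
\begin{enumerate}
\item Using Fact~\ref{fact:sdp}, find a degree-$D$ pseudo-matching $\pE_j$ that maximizes $\pE_j\ip M{XNY^T}$ up to error $1$, subject to $x_{uv}=0$ for $(u,v)\in\Gamma$.
\item Add to $\Gamma$ all pairs $(u,v)$ with $\pE_j[x_{uv}]>\eta/2$.
\end{enumerate}
\item Return $\Gamma$ and $R=\frac1k\sum_j\pE_j[XNY^T]$.
\end{enumerate}}

\begin{lemma}\label{lem:peel}
The set $\Gamma$ is $(6/\eta^2)$-bounded, $R\in\mathcal R_{\eta,D}$, and $\ip M{N^{\pi,\tau}}\le\ip MR+1$ for all partial matchings $\pi,\tau$ with $\pi\cap\Gamma=\emptyset$.
\end{lemma}
\begin{proof}
By \eqref{eq:marg}, each of the $k\le3/\eta$ rounds adds at most $2/\eta$ pairs to any row or column. A pair that exceeds $\eta/2$ in one round has value $0$ in all later rounds. So the average of the $\pE_j$ gives each $x_{uv}$ value at most $\eta/2+1/k\le\eta$, and $R\in\mathcal R_{\eta,D}$. Finally, evaluation at $(\pi,\tau)$ is feasible in every round.
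\end{proof}

\subsection{Pseudo-Matchings Cannot Align Independent Matrices}\label{ssec:cert}

\begin{proposition}\label{prop:cert}
For every $0<\kappa<1$ there is an even $D=\poly(1/\kappa)$ such that independent random sign matrices $S,S'$ satisfy
$$\E_{S,S'}\ \sup_{\pE}\ \pE\ip S{XS'Y^T}\le\kappa n^2\;,$$
where the supremum is over all degree-$D$ pseudo-matchings.
\end{proposition}

We need two lemmas. The first says that sparse real matrices cannot align $S$ with $S'$.

\begin{lemma}\label{lem:net}
Fix $0<p\le1$. With probability $1-e^{-\Omega(n)}$, we have $\|S\|,\|S'\|\le C_0\sqrt n$, and all real matrices $P,Q$ with at most $pn^2$ nonzero entries each satisfy
$$\ip S{PS'Q^T}\le5C_0\sqrt{p\ln(9e/p)}\cdot n^{3/2}\,\|P\|_4\|Q\|_4\;.$$
\end{lemma}
\begin{proof}
Fix $S'$ with $\|S'\|\le C_0\sqrt n$. For each set of $\lfloor pn^2\rfloor$ positions, consider the space of matrices supported there, with the norm $\|\cdot\|_4$. Its unit sphere has a $1/4$-net of size at most $9^{pn^2}$. There are at most $(e/p)^{pn^2}$ such sets, so the nets contain at most $m=(9e/p)^{pn^2}$ points in total.

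For net points $P,Q$, H\"older's inequality for Schatten norms gives $\|PS'Q^T\|_F\le C_0\sqrt n$. By Hoeffding's inequality, $\ip S{PS'Q^T}$ exceeds $s=C_0\sqrt{6n\ln m}$ with probability at most $m^{-3}$. So, except with probability $1/m$, this happens for no pair of net points. The supremum of a bilinear form over two unit spheres is at most twice its maximum over $1/4$-nets. It is therefore at most $2s$, which gives the bound.
\end{proof}

The second lemma turns a pseudo-matching into real matrices with controlled $4$-norms.

\begin{lemma}\label{lem:gauss}
Let $\pE$ be a pseudo-matching and let $f,g\in[-1,1]^{n\times n}$. Let $(P,Q)$ be centered and jointly Gaussian, with the second moments that $\pE$ assigns to $(f\circ X,\,g\circ Y)$. Then $\E[\|P\|_4\|Q\|_4]\le\sqrt{3n}$.
\end{lemma}
\begin{proof}
Such a Gaussian exists because $\pE$ is nonnegative on squares. Put $m_{uv}=\pE[x_{uv}]$ and $m_{uv,u'v'}=\pE[x_{uv}x_{u'v'}]$, so that $|\E P_{uv}P_{u'v'}|\le m_{uv,u'v'}$. We have $\|P\|_4^4=\sum P_{uv}P_{u'v}P_{u'v'}P_{uv'}$, and Wick's formula gives
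$$\E\|P\|_4^4\le\sum_{u,u',v,v'}\big(m_{uv,u'v}\,m_{u'v',uv'}+m_{uv,uv'}\,m_{u'v,u'v'}+m_{uv,u'v'}\,m_{u'v,uv'}\big)\;.$$
The first product vanishes unless $u=u'$, so it sums to $\sum_u(\sum_vm_{uv})^2\le n$. The second vanishes unless $v=v'$, and it also sums to at most $n$. For the third, \eqref{eq:marg} gives $m_{u'v,uv'}\le m_{u'v}$ and $\sum_{v'}m_{uv,u'v'}\le m_{uv}$. So it sums to at most $\sum_v(\sum_um_{uv})^2\le n$. Hence $\E\|P\|_4^4\le3n$, and likewise for $Q$. Cauchy--Schwarz completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cert}]
Let $t$ be a large integer. Set $D=6t+16$, $\theta=t^{-1/4}$ and $p=C_0^2t^{-1/2}\le1$. Suppose that the conclusion of Lemma~\ref{lem:net} holds, and fix a degree-$D$ pseudo-matching $\pE$. Define the quadratic polynomials
$$C_{uw}=S_{uw}\sum_{v,z}x_{uv}y_{wz}S'_{vz}\;.$$
Below, $\E_u$ and $\E_w$ denote averages over $[n]$. We must bound $\mu=\pE\,\E_{u,w}C_{uw}=n^{-2}\,\pE\ip S{XS'Y^T}$.

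\medskip\noindent{\bf Step 1: Passing to a test of higher degree.}
Let $\Phi_u=\E_wC_{uw}$ and $\Psi_w=\E_uC_{uw}\Phi_u$. We have the polynomial identities $\E_w\Psi_w=\E_u\Phi_u^2$ and $\E_w\Psi_w^2=\E_{u,w}\Phi_uC_{uw}\Psi_w$. Two applications of Cauchy--Schwarz give
$$\pE\,\E_{u,w}\Phi_uC_{uw}\Psi_w\ge\big(\pE\,\E_w\Psi_w\big)^2=\big(\pE\,\E_u\Phi_u^2\big)^2\ge\mu^4\;.$$

\noindent{\bf Step 2: Sampling seeds.}
Draw three independent sequences of length $t$ from $[n]$: a uniform sequence $(w_i)$ of distinct elements, a uniform sequence $(u_i)$ of distinct elements, and an i.i.d.\ uniform sequence $(w'_i)$. The polynomials
$$\hat\Phi_u=\frac1t\sum_iC_{uw_i}\;,\qquad\hat\Psi_w=\frac1t\sum_iC_{u_iw}C_{u_iw'_i}$$
are independent and have expectations $\Phi_u$ and $\Psi_w$. So we can fix these $3t$ {\em seeds} in such a way that the degree-$8$ polynomial $\Theta=\E_{u,w}\hat\Phi_uC_{uw}\hat\Psi_w$ has $\pE[\Theta]\ge\mu^4$.

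\medskip\noindent{\bf Step 3: Conditioning on the seeds.}
For each $u_i$, write $1=\sum_vx_{u_iv}+(1-\sum_vx_{u_iv})$, and do the same in the $Y$ variables for $w_i$ and $w'_i$. Multiplying out expresses $1$ as a sum of products $h$ of $3t$ indicators. Each $h$ specifies, for every seed, either its image or that it is unmatched. Then $\pE[\Theta]$ is a convex combination of the values $\pE_h[\Theta]$ with $\pE[h]>0$. Choose $h$ with $\pE_h[\Theta]\ge\mu^4$.

Under $\pE_h$, the variables of the seeds can be replaced by the constants that $h$ specifies. This turns $\hat\Phi_u$ into $\sum_vx_{uv}f_{uv}$ and $\hat\Psi_w$ into $\sum_zy_{wz}g_{wz}$, where
$$f_{uv}=\frac1t\sum_iS_{uw_i}b_i(v)\;,\qquad g_{wz}=\frac1t\sum_iS_{u_iw}b'_i(z)$$
for some numbers $b_i(v),b'_i(z)\in\{0,\pm1\}$. Using the matching constraints, we get
\begin{equation}\label{eq:cond}
\mu^4n^2\le\sum_{u,v,w,z}f_{uv}\,g_{wz}\,S_{uw}S'_{vz}\,\pE_h[x_{uv}y_{wz}]\;.
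\end{equation}

\noindent{\bf Step 4: Sparsifying and rounding.}
Since the $w_i$ are distinct, each column of $f$ is $S$ applied to a vector of squared length at most $1/t$. So $\|f\|_F^2\le C_0^2n^2/t$, and at most $pn^2$ entries of $f$ exceed $\theta$ in absolute value. The same holds for $g$, with $S^T$ in place of $S$. Let $f',g'$ be obtained by zeroing all other entries. The numbers $\pE_h[x_{uv}y_{wz}]$ are nonnegative and sum to at most $n^2$. Hence replacing $f,g$ by $f',g'$ changes the right side of \eqref{eq:cond} by at most $\theta n^2$.

Let $(P,Q)$ be the Gaussian of Lemma~\ref{lem:gauss} for $\pE_h,f',g'$. Almost surely, $P$ and $Q$ each have at most $pn^2$ nonzero entries. By Lemmas~\ref{lem:net} and~\ref{lem:gauss},
$$\mu^4n^2\le\theta n^2+\E\ip S{PS'Q^T}\le\Big(\theta+5C_0\sqrt{3p\ln(9e/p)}\Big)n^2=O\big(t^{-1/4}\sqrt{\ln t}\big)\,n^2\;.$$
So $\mu\le\kappa/2$ for a suitable $t=\poly(1/\kappa)$. When the conclusion of Lemma~\ref{lem:net} fails, which has probability $e^{-\Omega(n)}$, we still have $\mu\le1$.
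\end{proof}

\subsection{Test Matrices Have Small Width}\label{ssec:width}

\begin{lemma}\label{lem:width}
For every $0<\eta<1$ there is an even $D=\poly(1/\eta)$ with $\wid(\mathcal R_{\eta,D})\le\sqrt{2\eta}$.
\end{lemma}
\begin{proof}
Take $D$ from Proposition~\ref{prop:cert} with $\kappa=\eta/4$. For $R=\pE[XNY^T]$ we have
$$\ip SR=\ip{\pE[X^TSY]}N\le n\,\|\pE[X^TSY]\|_F\;.$$
By Jensen's inequality, it suffices to show that $\E_S\sup\|\pE[X^TSY]\|_F^2\le2\eta n^2$, where the supremum is over $\eta$-spread $\pE$.

Introduce a second copy $(X',Y')$ of the variables, and let $\pE^{(2)}=\pE\otimes\pE$. Its moment matrix is a Kronecker product of positive semidefinite matrices. So $\pE^{(2)}$ is nonnegative on squares of polynomials of degree at most $D/2$ in each copy. Put $P=XX'^T$ and $Q=YY'^T$. These satisfy the matching constraints modulo those of the two copies. For example,
$$P_{uu'}P_{uu''}\equiv\sum_vx_{uv}x'_{u'v}x'_{u''v}\equiv\ind[u'=u'']\,P_{uu'}\;.$$
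Thus $\pE^{(2)}$ induces a degree-$D$ pseudo-matching in the variables $(P,Q)$. This remains true if some entries of $P$ are replaced by $0$. Expanding the square gives
$$\|\pE[X^TSY]\|_F^2=\sum_{u,u',w,w'}S_{uw}S_{u'w'}\,\pE^{(2)}[P_{uu'}Q_{ww'}]\;.$$
By \eqref{eq:marg}, the terms with $u=u'$ contribute at most
$$n\sum_u\pE^{(2)}[P_{uu}]=n\sum_{u,v}\pE[x_{uv}]^2\le\eta n^2\;.$$

We decouple the remaining terms. Their sum is $4$ times the expectation, over a uniformly random $I\subseteq[n]$, of the part with $u\in I$ and $u'\notin I$. Fix $I$. Let $S_1$ agree with $S$ on the rows in $I$, let $S_2$ agree with $S$ on the other rows, and fill in both with fresh random signs. Then $S_1$ and $S_2$ are independent random sign matrices. The part in question equals $\pE^{(2)}\ip{S_1}{P^IS_2Q^T}$, where $P^I$ is $P$ with the entries outside $I\times([n]\setminus I)$ replaced by $0$. By Proposition~\ref{prop:cert}, its expected supremum is at most $\kappa n^2$. The total is at most $(\eta+4\kappa)n^2=2\eta n^2$.
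\end{proof}

\subsection{Putting Everything Together: Proof of Proposition~\ref{prop:reg}}\label{ssec:together}
Let $T=\lceil16/\gamma^2\rceil$, $L=2^T$ and $\eta=(\gamma/(20L^2))^2$. Take $D$ from Lemma~\ref{lem:width}, and write $\mathcal R=\mathcal R_{\eta,D}$.

\boxit{{\bf Algorithm} {\tt Decompose}\\
Input: graphs $G_1,G_2$ on $[n]$ and $0<\gamma<1$.
\begin{enumerate}
\item Let $\mathcal P=\{J\}$.
\item For each $W\in\mathcal P$, $b\in\{0,1\}$ and $s\in\{\pm1\}$, run {\tt Peel} on $M=s(G_1-p_WJ)\circ W$ and $N=N_b$.
\item For each $W$, let $v_W$ be the largest value of $\ip MR$ among its four calls, and let $R_W$ be the matrix that attains it.
\item If $\sum_Wv_W\le\gamma n^2/4$, return $\mathcal P$ and the union $\Gamma$ of the sets just found in Step~2.
\item Otherwise, replace each $W$ by $W\circ R_W$ and $W\circ(J-R_W)$, discard zero cells, and go to Step~2.
\end{enumerate}}

\paragraph{Termination.}
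The energy $\sum_W|W|p_W^2$ lies in $[0,n^2]$. Splitting $W$ into $W_1=W\circ R_W$ and $W_2=W-W_1$ increases it by $\sum_i|W_i|(p_{W_i}-p_W)^2$. Since $|v_W|=|W_1|\,|p_{W_1}-p_W|$, this increase is at least $v_W^2/|W|$. (If $W_1=0$, then $v_W=0$.) We have $\sum_W|W|=n^2$, so by Cauchy--Schwarz each execution of Step~5 increases the energy by at least $(\sum_Wv_W)^2/n^2>\gamma^2n^2/16$.

Hence Step~5 is executed at most $T$ times, and there are never more than $L$ cells. The algorithm solves $O_\gamma(1)$ semidefinite programs of size $n^{O(D)}$, so it runs in polynomial time. By Lemma~\ref{lem:peel}, $\Gamma$ is $K$-bounded with $K=24L/\eta^2$.

\paragraph{Property (i).}
Let $\mathcal D=\mathcal R\cup(J-\mathcal R)$. Since $0\in\mathcal R$,
$$\sup_{M\in\mathcal D}\ip SM\le\sup_{R\in\mathcal R}\ip SR+\sup_{R\in\mathcal R}\ip{-S}R+|\ip SJ|\;.$$
By Lemma~\ref{lem:width}, $\wid(\mathcal D)\le2\sqrt{2\eta}+1/n$. Let $\mathcal C$ be the family of entrywise products of $T$ members of $\mathcal D$. It depends only on $n$ and $\gamma$. It contains every cell, because $R_W\in\mathcal R$ and $J\in\mathcal D$. Induction with \eqref{eq:prod} gives
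$$\wid(\mathcal C)\le3\big((3/2)^T-1\big)\wid(\mathcal D)\le3L\big(2\sqrt{2\eta}+1/n\big)\le\gamma/L\;.$$

\paragraph{Property (ii).}
Let $\pi\cap\Gamma=\emptyset$. Applying Lemma~\ref{lem:peel} with both signs $s$ shows that
$$\big|\ip{(G_1-p_WJ)\circ W}{N_b^{\pi,\tau}}\big|\le v_W+1$$
for every $W$ and $b$. The sum in (ii) is therefore at most $\gamma n^2/2+2L\le\gamma n^2$. This proves Proposition~\ref{prop:reg}, and with it Theorems~\ref{thm:formal} and~\ref{thm:main}. \qed

\section{Minimax Bound and Breakdown Point}\label{sec:lb}

\subsection{Minimax Bound for List Recovery}
The optimal attack gives up on a set of about $\beta n$ vertices and removes all correlation at the others.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $h=\lceil\alpha n\rceil$, $z=\min\{h,\lfloor(\beta+\eps)n\rfloor\}$, $H=[h]$ and $Z_0=[z]$. The adversary modifies $(A,B)$ as follows and then relabels the second graph by $\pi^*$. Pairs inside $Z_0$ are left alone. Pairs not contained in $H$ become non-edges in both graphs. For each remaining pair, independently, $(a,b)$ is replaced by $(a',b')$ using an optimal coupling in \eqref{eq:c}.

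If $z=h$, there are no edits inside $H$. Otherwise, since $\beta^2\ge\alpha^2-\delta/c(\nu)$, their expected number is
$$c(\nu)\Big(\tbinom h2-\tbinom z2\Big)\le\tfrac12\big(\delta-c(\nu)\eps^2\big)n^2+O(n)\;.$$
By Hoeffding's inequality, the budget is exceeded with probability $e^{-\Omega(n^2)}$. In that event the adversary does nothing. This changes the expected number of recovered vertices by less than $1$, so we analyze the process without this exception.

Let $B'$ be the modified second graph before relabeling, and let $\sigma$ be a permutation that fixes $Z_0$ pointwise and preserves $H$. On the pairs of $H$ not inside $Z_0$, the entries of $B'$ are i.i.d.\ and independent of $G_1$ and of the other entries. So replacing $B'(u,w)$ by $B'(\sigma u,\sigma w)$, and $\pi^*$ by $\pi^*\circ\sigma$, preserves the joint law. It also leaves $G_1$ and $G_2$ unchanged. Hence $(G_1,G_2,\pi^*)$ and $(G_1,G_2,\pi^*\circ\sigma)$ have the same distribution.

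Let $U$ be either $H\setminus Z_0$ or $[n]\setminus H$, and let $u\in U$. By this symmetry, the list of $u$ contains each $\pi^*(u')$, $u'\in U$, with the same probability, which is then at most $K/|U|$. So each of the two sets contributes at most $K$ recovered vertices in expectation, and $Z_0$ contributes at most $z$.
\end{proof}

\subsection{The Breakdown Point}
\begin{proof}[Proof of Corollary~\ref{cor:break}]
Let $q=\sqrt{1+\rho}/2$. Then $\nu_\rho$ gives mass $q^2$ to each of $00$ and $11$, and mass $1/2-q^2$ to each of $01$ and $10$. Moving mass $q-1/2$ from $00$ to each of $01$ and $10$ produces the product of two $\mathrm{Bernoulli}(q)$ laws. So $c(\nu_\rho)\le2q-1=\sqrt{1+\rho}-1$.

Conversely, take a coupling in \eqref{eq:c} of cost $C$, in which $a'$ and $b'$ have means $(1+r_1)/2$ and $(1+r_2)/2$. Comparing marginals gives $C\ge(|r_1|+|r_2|)/2$, and so $r_1r_2\le C^2$. Comparing the probabilities of disagreement gives
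$$C\ge\Pr[a'\ne b']-\Pr[a\ne b]=(\rho-r_1r_2)/2\ge(\rho-C^2)/2\;.$$
Hence $C\ge\sqrt{1+\rho}-1$.

If $\delta<c(\nu)\alpha^2$, then $\beta>0$, and Theorem~\ref{thm:formal} gives a $K$-bounded $\Gamma$, for a constant $K$, that contains at least $\beta n/2$ true pairs. By K\"onig's edge coloring theorem, we can efficiently split $\Gamma$ into $K$ partial matchings. One of them contains at least $\beta n/(2K)$ true pairs, and we extend each to a permutation. If $\delta\ge c(\nu)\alpha^2$, then $\beta=0$. Any $O(1)$ permutations define lists of constant size, so Theorem~\ref{thm:lb} applies to them for every $\eps>0$.
\end{proof}

\appendix
\section{Proof of Corollary~\ref{cor:exact}}\label{app}
Let $\delta=\rho^2/100$, and apply Theorem~\ref{thm:formal} with $\eps=\delta$ to get lists of constant size $K$. Since $c(\nu_\rho)\ge0.4\rho$, the recovered set satisfies $n^2-|Z|^2\le\rho n^2/20$, and so $n-|Z|\le\rho n/20$. What remains is a standard seeded matching argument. From now on, we encode edges and non-edges by $\pm1$ and keep the diagonal zero.

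\paragraph{Generating Candidates.}
Let $s(u,v)=\frac1n\sum_wG_1(u,w)G_2(v,\pi^*w)$. By Hoeffding's inequality and the bound on the edits, with high probability
$$s(u,\pi^*u)\ge\rho-2\delta-o(1)\ \text{ for all }u,\qquad s(u,v)\le4\delta+o(1)\ \text{ for all }v\ne\pi^*u\;.$$
Draw $m=O(\rho^{-2}\log n)$ independent uniform vertices $w_i$. Enumerate the $(K+1)^m=\poly(n)$ ways of either skipping $w_i$ or assigning it an element $z_i$ of its list. Each choice gives a candidate map, which sends $u$ to a vertex $v$ maximizing $\frac1m\sum_iG_1(u,w_i)G_2(v,z_i)$, where skipped terms are omitted.

Consider the choice that assigns $\pi^*w_i$ when $w_i\in Z$ and skips $w_i$ otherwise. By Hoeffding's inequality, with high probability its scores are within $\rho/20+\rho/10$ of $s(u,v)$ for all $u,v$. Its candidate is then $\pi^*$.

\paragraph{Selecting a Candidate.}
Output a candidate $\pi$ that is a permutation and has $\sum_wG_1(u,w)G_2(\pi u,\pi w)\ge\rho n/2$ for every $u$. The true permutation passes this test. Suppose that another $\pi$ passes. Let $\sigma=(\pi^*)^{-1}\circ\pi$, and let $\Delta\ne\emptyset$ be the set of vertices that $\sigma$ moves. Undoing the edits gives
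$$\sum_{u\in\Delta}\sum_wA_{uw}B_{\sigma u,\sigma w}\ge(\rho/2-4\delta)|\Delta|n\ge0.4\rho|\Delta|n\;.$$
For fixed $\sigma$, the left side has mean at most $|\Delta|$, since only pairs swapped by $\sigma$ contribute. It is a function of the at most $|\Delta|n$ independent variables $(A_e,B_e)$ with $e$ meeting $\Delta$, and each of them changes it by at most $8$. By McDiarmid's inequality, the displayed bound holds with probability $e^{-\Omega(\rho^2|\Delta|n)}$. At most $n^{2j}$ permutations move exactly $j$ vertices. By a union bound, with high probability only $\pi^*$ passes. \qed

\end{document}
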